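\documentclass{article}

\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{rem}{Remark}[section]

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{{\mathbb{R}}}
\newcommand{\calD}{\mathcal{D}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\calF}{\mathcal{F}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\rank}{{\mathrm{rank}\,}}

\title{Second species solutions which break up an $N$ body system by one arbitrarily small mass}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We add a comet of small mass $\mu$ to a plane or spatial system of $N\ge3$ bodies with
arbitrary masses. Take any noncollinear initial state of the $N$ bodies with negative energy
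and nonzero angular momentum. We prove that for all small $\mu>0$ a comet with arbitrarily
small initial energy can break the system up, with escape speed independent of $\mu$.
For linearly stable nonhomographic motions, such as those on the KAM tori of the planetary
problem, a comet with initial velocity bounded independently of $\mu$ does this in time
$O(|\ln\mu|)$, and this order is optimal. The solutions are of second species in the sense
of Poincar\'e: the comet shadows a long chain of collisions with the other bodies.
\end{abstract}

\section{Introduction}

Consider $N\ge3$ bodies in $\R^d$, $d=2$ or $3$, with arbitrary masses
$m_1,\dots,m_N>0$, $\sum m_i=1$. Let $r_{ij}=|q_i-q_j|$. We use the mass metric
$\langle q,q'\rangle=\sum m_i\,q_i\cdot q_i'$, with norm $\|\cdot\|$ and gradient $\nabla$.
The equations of motion are
\begin{equation}\label{eq:N}
\ddot q=\nabla U(q),\qquad U(q)=\sum_{i<j}\frac{m_im_j}{r_{ij}}.
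\end{equation}
The phase space $\calM$ consists of the states $x=(q,v)$, $v=\dot q$, with all $r_{ij}>0$ and
the center of mass at rest at the origin. The flow $\phi^t$ preserves energy and angular
momentum:
$$
H=\|v\|^2/2-U(q),\qquad G=\sum m_i\,q_i\times v_i.
$$

If one mass dominates, a set of positive measure in $\calM$ is filled with quasiperiodic
motions \cite{Arnold,Fejoz,CP}. It is expected that this stability is fragile.
Herman \cite{Herman} asked whether the nonwandering set, and with it the set of bounded
motions, is nowhere dense on every energy level. This is open.
Unstable solutions have been constructed in special parts of the phase space, for instance
near parabolic motions \cite{GMPS} and in strongly hierarchical systems \cite{CFG}.
These constructions do not start from a prescribed motion of prescribed masses.

Newton named comets, along with the planets themselves, as a source of growing disorder in
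the Solar system (Opticks, Query 31). Let us add to the $N$ {\it heavy bodies}
a {\it comet} $q_0$ of small mass $\mu$:
\begin{equation}\label{eq:full}
\ddot q_i=(\nabla U)_i+\mu\frac{q_0-q_i}{|q_0-q_i|^3},\qquad
\ddot q_0=\sum_{i=1}^Nm_i\frac{q_i-q_0}{|q_i-q_0|^3}.
\end{equation}
For $\mu=0$ the heavy bodies do not feel the comet. We ask what it can do to them for
arbitrarily small $\mu>0$.

Solutions which shadow chains of collision orbits go back to Poincar\'e, who called them
second species solutions. Bolotin and MacKay \cite{BM} constructed chaotic ones in the
restricted 3 body problem. Bolotin and Negrini \cite{BN,BN2} obtained periodic ones in the
nonrestricted problem with two small masses, and Bolotin \cite{Bolotin} proved general
shadowing theorems. In these works a near collision looks like a reflection because the
colliding masses are small. For arbitrary masses the same happens when the relative speed
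is large, as in the $n$ center problem at high energy \cite{Knauf}.

So let the comet have large speed $V$. It can be made to travel between the heavy bodies,
turning sharply around each. While it goes back and forth between $q_i$ and $q_j$, the
product $Vr_{ij}$ is almost constant, and the two bodies are pushed apart with mean force
$\mu V^2/r_{ij}$. If the comet always chooses the pair which contracts fastest, $V$ grows
exponentially. After time $O(|\ln\mu|)$ the force no longer tends to zero with $\mu$.
From then on the heavy bodies obey a control system, the control being the itinerary of the
comet.

In this paper we justify this description and show that the control system can be
steered to escape. It follows that, whatever the masses, the stability of an $N$ body
system does not survive the addition of one suitably placed body, however light.

\begin{rem}
This does not answer Herman's question, since the number of bodies is increased and the
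initial state of the comet is very special. The result is asymptotic in a small mass, like the
density of collision orbits in the restricted problem \cite{GKZ}. On the other hand, the
masses and the initial state of the heavy bodies are not perturbed at all.
\end{rem}

\begin{rem}
Exponential acceleration by switching between periodic orbits is due to Gelfreich and Turaev
\cite{GT}, who studied billiards with prescribed motion of the boundary. Energy exchange
between a light particle and a heavy wall was studied in \cite{STGR}. The use of repeated
flybys of a small body to move a planet was proposed in \cite{KLA}, and a light messenger
also drives the noncollision singularities of \cite{Xue}.
\end{rem}

\section{Main results}

We consider solutions of (\ref{eq:full}) in the frame of the center of mass of all $N+1$
bodies. Let $x(t)\in\calM$ be the state of the heavy bodies relative to their own center of
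mass. We call the comet {\it $C$-separated} at time $t$ if
$C^{-1}\le|q_0(t)-q_i(t)|\le C$ for all $i\ge1$.

We say that a solution {\it breaks up at time $T$ with speed $c>0$} if it has no
singularities on $[0,T]$, and if it and all solutions with nearby initial conditions have
the following properties:
\begin{itemize}
\item The $N$ body motion $\phi^t(x(T))$ satisfies $\max r_{ij}\ge ct$ for all $t\ge0$
for which it is defined.
\item The solution of (\ref{eq:full}) itself satisfies $\max_{i\ge1}|q_i(t)|\ge c(t-T)$
for all $t\ge T$ for which it is defined.
\end{itemize}
Solutions ending in a collision have measure zero \cite{Saari}, and solutions ending in any
other singularity are unbounded \cite{Zeipel}. Thus almost all of these solutions are free
of collisions and unbounded.

In our results $c$ does not depend on $\mu$. The center of mass of the heavy bodies is
$-\mu q_0$. So by the second property their mutual distances grow linearly also in the
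presence of the comet, unless the comet later acquires a speed of order $\mu^{-1}$.
We do not rule out the last possibility.

\begin{thm}\label{thm:all}
Let $x\in\calM$ be a state with noncollinear configuration, $H(x)<0$ and $G(x)\ne0$.
For any $K_0\in(0,|H(x)|)$ there exist $c,C,\mu_0>0$ such that for every $\mu\in(0,\mu_0]$
system (\ref{eq:full}) has a solution with the following properties:
\begin{itemize}
\item $x(0)=x$, and at $t=0$ the comet is $C$-separated and has kinetic energy $K_0$.
\item The solution breaks up with speed $c$ at a time $T\le C$.
\end{itemize}
\end{thm}

Here the mass, momentum and energy of the comet are as small as we like, but its initial
speed is of order $\mu^{-1/2}$. In the next two theorems the initial conditions of all $N+1$
bodies lie in a compact set independent of $\mu$.

A solution of (\ref{eq:N}) is {\it homographic} if the ratios of the $r_{ij}$ are constant.
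We call $x$ {\it linearly stable} if the closure $\calT$ of its forward orbit in $\calM$ is
compact and $\max_\calT\|D\phi^t\|$ grows subexponentially as $t\to+\infty$.
For example, on the maximal KAM tori of the planetary problem the growth is polynomial.

\begin{thm}\label{thm:stable}
Let $x$ be linearly stable, $G(x)\ne0$, and suppose that $\calT$ contains no homographic
solution. There exist $c,C,\mu_0>0$ such that for every $\mu\in(0,\mu_0]$
system (\ref{eq:full}) has a solution with the following properties:
\begin{itemize}
\item $x(0)=x$, and at $t=0$ the comet is $C$-separated and $|\dot q_0|\le C$.
\item The solution breaks up with speed $c$ at a time $T\le C|\ln\mu|$.
\end{itemize}
\end{thm}

Without any assumption on the linearized flow we have:

\begin{thm}\label{thm:compact}
Let $D\subset\calM$ be a compact set on which $G\ne0$ and which contains no complete
homographic orbit. There exist $C,\mu_0>0$ such that for every $x\in D$ and $\mu\in(0,\mu_0]$
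system (\ref{eq:full}) has a solution on an interval $[0,T]$, $T\le C|\ln\mu|$, such that
$$
x(0)=x,\qquad |\dot q_0(0)|\le C,\qquad x(T)\notin D,
$$
and the comet is $C$-separated at $t=0$ and $t=T$.
\end{thm}

The logarithmic time can not be improved.

\begin{prop}\label{prop:lower}
Suppose the forward orbit of $x$ has compact closure in $\calM$. For any $C>0$ there exists
$c>0$ such that the following holds for small $\mu$. If $x(0)=x$, and at $t=0$ the comet is
$C$-separated with $|\dot q_0|\le C$, then $|x(t)-\phi^t(x)|\le\sqrt\mu$ at all times
$t\in[0,c|\ln\mu|]$ when the comet is $C$-separated.
\end{prop}

In section \ref{sec:escape} we give an open condition which implies break up.
In section \ref{sec:control} we introduce the averaged control system and prove that it can
be brought to a state satisfying this condition. In section \ref{sec:shadow} we show that
system (\ref{eq:full}) realizes the controls, and in section \ref{sec:proof} we prove the
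results stated above. The shadowing rests on a local connection result,
Lemma \ref{lem:connect}, which is proved in section \ref{sec:reg}.

\section{Escaping states}
\label{sec:escape}

We use a one-dimensional variant of Graf's convex function \cite{Graf}.
Take $n$ bodies with total mass $M$ and center of mass at the origin. For a unit vector
$e$, a number $\ell>0$ and a set $A$ of bodies with mass $m_A$ put
$$
g_A=\sum_{i\in A}m_i\,e\cdot q_i-\ell\,m_A(M-m_A),\qquad
p_A=\sum_{i\in A}m_i\,e\cdot\dot q_i,\qquad g=\max_Ag_A\ge0.
$$
We call $A$ {\it maximal} if $g_A=g$. Let $A$ be maximal, $i\in A$ and $j\notin A$.
Comparing $A$ with $A\setminus\{i\}$ and $A\cup\{j\}$ we get
\begin{equation}\label{eq:cut}
e\cdot q_i\ge\ell(M-2m_A+m_i),\qquad e\cdot q_j\le\ell(M-2m_A-m_j).
\end{equation}
Hence $e\cdot(q_i-q_j)\ge\ell(m_i+m_j)$, and the total attraction between $A$ and its
complement is at most $n^2/16\ell^2$, whatever the masses.

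Let $\ell=\ell(t)$ be an affine function. Along a solution, $g$ is the maximum of finitely
many smooth functions, so in the sense of distributions
\begin{equation}\label{eq:convex}
\ddot g\ge-n^2/16\ell^2.
\end{equation}
Additional repulsive pair forces can only increase the right hand side.
If $\ell$ is constant and $g$ is differentiable at $t$, then $p_A(t)=\dot g(t)$ for all
maximal $A$.

Fix $R>0$. Let $\calE_R$ be the set of $x\in\calM$ with $\|q\|>R$ such that, for some $e$
and $\ell$,
$$
p_A>N^2\ell^{-1/2}\quad\mbox{for all maximal }A.
$$
This set is open and rotation invariant.

\begin{lem}\label{lem:escape}
For any $x^*\in\calE_R$ there exists $c>0$ with the following property. If a solution of
(\ref{eq:full}) is defined on $[0,T]$, $x(T)$ is close enough to $x^*$, and
$\mu(1+|q_0(T)|+|\dot q_0(T)|)$ is small enough, then it breaks up at time $T$ with speed $c$.
\end{lem}

\proof Let $e,\ell$ correspond to $x^*$ and put $c=\ell^{-1/2}$. Form $g$ for the $N+1$
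bodies with $\ell(t)=\ell+c(t-T)$. If $A$ is maximal at time $T$, then $A\setminus\{0\}$ is
maximal for $x^*$, so $p_A>N^2c$. By (\ref{eq:convex}), for $t\ge T$,
$$
\dot g\ge c\left(N^2-M^2/4-(N+1)^2/16\right)\ge c .
$$
For maximal $A$ we have $g\le\sum_{i\in A}m_i\,e\cdot q_i=-\sum_{i\notin A}m_i\,e\cdot q_i$,
and one of these sums does not involve the comet. Hence $\max_{i\ge1}|q_i|\ge g\ge c(t-T)$.
The same argument applies to the $N$ body motion, for which $\max r_{ij}\ge\max|q_i|$.
The assumptions are open, so they hold for nearby solutions. \qed

\section{Averaged system}
\label{sec:control}

We label the pairs of heavy bodies by $a=\{i,j\}$. A {\it control} is a measurable function
$u(t)=(u_a(t))$ with $u_a\ge0$ and $\sum u_a=1$. One should think of $u_a$ as the fraction of
time which the comet spends between the bodies of the pair $a$, and of $K=\mu V^2/2$ as its
energy. The averaged system is
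\begin{equation}\label{eq:control}
\dot q=v,\qquad \dot v=\nabla U+2K\sum_au_a\nabla\ln r_a,\qquad
\dot K=-2K\sum_au_a\frac{\dot r_a}{r_a}.
\end{equation}
It does not contain $\mu$, and it preserves $G$ and $E=H+K$. For $I=\|q\|^2/2$ and
$P=\langle q,v\rangle$ we have, for any control,
\begin{equation}\label{eq:LJ}
\dot I=P,\qquad \dot P=2E+U.
\end{equation}
Let $\Gamma$ be the manifold of collinear configurations. We call a trajectory {\it proper}
if $v$ is not tangent to $\Gamma$ at any moment when $q\in\Gamma$.

\begin{thm}\label{thm:control}
Let $x\in\calM$ have noncollinear configuration, $G(x)\ne0$, $K>0$ and $E=H(x)+K<0$.
Then for any $R>0$ there is a proper trajectory of system (\ref{eq:control}) which starts at
$(x,K)$ and ends at a state in $\calE_R$.
\end{thm}

In the proof we replace $\R^d$ by the span of the $q_i$ and $v_i$, which has dimension 2 or 3.
Since $K=E-H$, the system lives on
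$$
Z=\{y\in\calM:\ G(y)=G(x),\ H(y)<E\}.
$$
This is an analytic manifold because $G(x)\ne0$.

For $\kappa=(\kappa_a)$ with all $\kappa_a>0$ let $\Phi_\kappa=\sum\kappa_ar_a^{-2}$.
The feedback $u_a=\kappa_ar_a^{-2}/\Phi_\kappa$ defines an analytic vector field $X_\kappa$
on $Z$. Along its orbits $s=K/\Phi_\kappa$ is constant, and the bodies move with Hamiltonian
$H+s\Phi_\kappa=E$. The potential $s\Phi_\kappa-U$ is bounded below and tends to $+\infty$ at
collisions. Thus $X_\kappa$ is complete, velocities are bounded on each orbit, and an orbit
with bounded $q$ has compact closure in $Z$. Further, $X_\kappa/K$ is the Hamiltonian vector
field of the function $\ln\Phi_\kappa-\ln(E-H)$. So $X_\kappa$ preserves the Liouville measure
divided by $K$, and hence a smooth measure on $Z$.

\begin{lem}\label{lem:push}
If the forward $X_\kappa$-orbit of $y\in Z$ is unbounded, then $\calE_R$ can be reached from
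$y$ by following $X_\kappa$ and then some $X_{\kappa'}$.
\end{lem}

\proof On the orbit $U>|E|$, so $\min r_a$ is bounded above and $K=s\Phi_\kappa\ge K_*>0$.
Take large $\rho$ and $\ell=\rho^{3/4}$. The constants below do not depend on $\rho$.
Consider the first moment when the maximum of $g$ over all unit vectors equals $\rho$, and
fix a maximizing $e$. At this moment the right derivative of $g$ is nonnegative,
$\|q\|\le C\rho$, and there are bodies with $e\cdot q_i\ge\rho$ and $e\cdot q_j\le-\rho$.

Now replace the potential $s\Phi_\kappa$ by
$$
\Phi_{\kappa'}=s\Phi_\kappa/2+s'r_{ij}^{-2},
$$
where $s'$ is chosen so that the current value $K$ does not change. Then $s'\ge2K_*\rho^2$.
The speeds of the bodies are bounded by a constant $v_*$ determined by $E$ and
$s\Phi_\kappa/2-U$. So for time $\rho/2v_*$ we have $e\cdot q_i\ge\rho/2$,
$e\cdot q_j\le-\rho/2$ and $r_{ij}\le C'\rho$. By (\ref{eq:cut}), every maximal set contains
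$i$ and not $j$. The repulsion of these two bodies has $e$-component at least $c/\rho$, so
$$
\ddot g\ge c\rho^{-1}-N^2\rho^{-3/2}\ge c/2\rho .
$$
On the second half of the time interval $\dot g\ge c/8v_*>N^2\ell^{-1/2}$ and $\|q\|>R$.
\qed

\begin{lem}\label{lem:component}
The connected component of $x$ in $Z$ contains a point whose forward $X_\kappa$-orbit enters
$\calE_R$.
\end{lem}

\proof We first show that the component contains states with arbitrarily large $U$, bounded
$v$, and $\|q\|$ bounded above and below. The fibers of $Z$ over configurations are convex, so
we may replace $v$ by the rigid rotation with angular momentum $G$, which has the least
kinetic energy. If $d=3$, rotate the configuration, without increasing this energy, until $G$
lies on the axis of the largest moment of inertia. Then contract it along this axis.
The kinetic energy stays constant and $U$ does not decrease. Either $U\to\infty$, or we
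arrive at a configuration in the plane orthogonal to $G$.

On a sphere $\|q\|={\rm const}$ of plane configurations the energy of the rigid rotation is
constant. In $\R^{2N-2}$ we have $\Delta U>0$, and $U$ is homogeneous of degree $-1$. So on the
unit sphere its spherical Laplacian is $\Delta U+(2N-5)U>0$. Thus $U$ has no local maxima on
a sphere (a known fact, cf.\ \cite{Moeckel}), and it is unbounded on every component of a
set $\{U>{\rm const}\}$. This proves the claim.

When $U$ is large we can add a large multiple of $q$ to $v$ without leaving $Z$. We get a
state with bounded $q$ and arbitrarily large $P$. By (\ref{eq:LJ}), on its orbit
$I(1)\ge P(0)+E$. Hence for $\ell=1$ and suitable $e$ the function $g$ grows in unit time from
a bounded value to an arbitrarily large one. At some moment $g$ is differentiable and both
$g$ and $\dot g$ are large. Then the state is in $\calE_R$. \qed

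\medskip

Let $\calF$ be the family consisting of all $X_\kappa$ and of the generator of rotations about
$G$. The $\calF$-orbit of a point consists of its images under compositions of the
corresponding flows, with times of both signs. We use two standard theorems, see
\cite[Chapters 5 and 8]{AS}.
\begin{itemize}
\item (Nagano--Sussmann.) Orbits of an analytic family are immersed submanifolds, and their
tangent spaces are spanned by the Lie algebra which the family generates.
\item (Krener.) If this algebra spans the whole tangent space at $y$, then for any $\tau>0$ the
set reached from $y$ with nonnegative times of sum less than $\tau$ has interior points
arbitrarily close to $y$.
\end{itemize}

In Jacobi coordinates orthonormal for the mass metric, $q$ is a $d\times(N-1)$ matrix.
We call a state {\it regular} if $\rank q=\min(d,N-1)$ and the $q_i,v_i$ span $\R^d$.

\begin{lem}\label{lem:rank}
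The $\calF$-orbit of any regular state is open in $Z$. So is the $\calF$-orbit of $x$.
\end{lem}

\proof Near a regular state let $\calL$ be the module over smooth functions generated by the
Lie algebra of $\calF$. It is closed under brackets. Fix one field $X=X_\kappa$.

The differences $X_{\kappa'}-X$ have zero $q$-component. Their $v$-components span the space
$W_q$ generated by the vectors $\nabla\ln(r_a/r_b)$. For a configuration of maximal rank, only
infinitesimal rotations and dilations preserve all $r_a/r_b$. Hence
$$
W_q=\{w:\ G(q,w)=0,\ \langle q,w\rangle=0\}.
$$
Thus $\calL$ contains $Y_w=(0,w(q))$ for any smooth section $w$ of $W$. These fields span all
directions in $Z$ which preserve $q$ and $P$. The bracket $Z_w=[Y_w,X]$ has $q$-component
$w(q)$, and by (\ref{eq:LJ}) it preserves $I$ and $P$.

Among the sections of $W$ are the projections to the spheres $I={\rm const}$ of the fields
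$qS$, with $S$ a symmetric $(N-1)\times(N-1)$ matrix. Symmetric matrices generate the Lie
algebra of all matrices. So the $Z_w$ and their brackets move $q$ in every direction which
preserves $I$ and the span of the $q_i$. (This is the falling cat effect, cf.\
\cite{Guichardet}.)

Let $\rank q=d$. Then the $\calF$-orbit contains a neighborhood of the given state in the level
set of $(I,P)$. The analytic function $U$ is not locally constant on spheres, so in this
neighborhood there is a point where $2E+U\ne0$ and $dU(w)\ne0$ for some $w\in W_q$. Moving
slightly along $X$ we get $P\ne0$ as well. At such a point $(dI,dP)$ takes the values
$(P,2E+U)$ on $X$ and $(0,dU(w))$ on $[Z_w,X]$. Hence the orbit has full dimension.

The other regular case is $N=d=3$. Let $\nu$ be the unit normal to the triangle. It is not
parallel to $G$, since otherwise the velocities would lie in the plane of the triangle.
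Using also the rotations about $G$, we obtain all directions which preserve $I$, $P$ and
$\chi=\nu\cdot G$. Let $I_1,I_2$ be the moments of inertia about the principal axes in the plane
of the triangle, and $G_1,G_2$ the components of $G$ along them. The plane turns with angular
velocity $(G_1/I_1,G_2/I_2)$, so
$$
X\chi=G_1G_2(I_2^{-1}-I_1^{-1}).
$$
Choose the point as before, with also $I_1\ne I_2$ and $G_1^2\ne G_2^2$. Let $\Omega\in\calL$
preserve $I,P,\nu$ and rotate the triangle in its plane. Then $(dI,dP,d\chi)$ takes the nonzero
value $(0,0,\Omega X\chi)$ on $[\Omega,X]$. Again the orbit has full dimension.

If $x$ is not regular, then $d=3$, $N\ge4$ and $\rank q=2$. Suppose its $\calF$-orbit has no
regular states. Then along the flow of $X$ the bodies lie in a moving plane with normal
$\nu(t)$, and the forces lie in this plane. Differentiating $\nu\cdot q_i=0$ we get
$$
\nu\cdot v_i=-\dot\nu\cdot q_i,\qquad 2\dot\nu\cdot v_i=-\ddot\nu\cdot q_i .
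$$
The first equation determines $\dot\nu$, and $\dot\nu\ne0$ at $x$ since $x$ spans $\R^3$.
The second says that $\dot\nu\cdot v_i$ is a linear function of $q_i$.
As $N\ge4$, there are numbers $\beta_i$, not all zero, with $\sum m_i\beta_i=0$ and
$\sum m_i\beta_iq_i=0$. The vector $w_i=\beta_i\dot\nu$ belongs to $W_q$, by the description
of $W_q$ for plane configurations. So for small $\beta$ the state $(q,v+w)$ is in the same
$\calF$-orbit. It has the same $\dot\nu$, but $\beta_i$ is not a linear function of $q_i$.
This contradicts the second equation. \qed

\medskip

Let $Z^*\subset Z$ consist of the following states:
\begin{itemize}
\item $q\in\Gamma$, if $(d,N)\ne(2,3)$;
\item $\rank q<d$, if $N>d+1$;
\item $\det q=\frac{d}{dt}\det q=0$, if $N=d+1$;
\item $q$ lies in the plane orthogonal to $G$, if $N=d=3$.
\end{itemize}
This is a closed semialgebraic set of codimension at least 2 in $Z$. Indeed, the projection
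of $Z$ to configurations is a submersion, except over $\Gamma$ for $d=3$. There the line must
be orthogonal to $G$, which gives dimension $4N-5$, while $\dim Z=6N-9$. The second and fourth
conditions on $q$ have codimension at least 2. In the third case, where $\rank q=d-1$, the
gradient of the rotation invariant function $\det q$ is nonzero and has zero angular momentum.
So $\frac{d}{dt}\det q$ is a nonconstant affine function on the fiber.

A state outside $Z^*$ is regular or becomes regular at once under the flow of $X_\kappa$, so its
$\calF$-orbit is open. The set $Z^*$ does not disconnect components of $Z$. Therefore the
$\calF$-orbit of $x$ is dense in the component of $x$.

\medskip

\noindent{\it Proof of Theorem \ref{thm:control}.} We use recurrence to reverse time, as in
\cite{Lobry}. Let $B_0$ be the set of points of $Z$ from which $\calE_R$ can not be reached by
following the fields $X_\kappa$ forward. It is closed, rotation invariant and forward
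invariant. Suppose $x\in B_0$. By Lemma \ref{lem:rank} and Krener's theorem, $x$ belongs to the
closure $B$ of the interior of $B_0$.

Fix $\kappa$ and let $\psi^t$ be the flow of $X_\kappa$. By Lemma \ref{lem:push}, every forward
orbit in $B_0$ has compact closure. By Poincar\'e's theorem, almost every interior point $y$
of $B_0$ is recurrent: $\psi^{t_k}(y)\to y$ with $t_k\to+\infty$. The interior of $B_0$ is
forward invariant, so $\psi^{-t}(y)=\lim\psi^{t_k-t}(y)\in B$. Hence $B$ is invariant under
$\psi^t$ for all $t\in\R$. Thus $B$ contains the $\calF$-orbit of $x$, and so the whole
component of $x$. This contradicts Lemma \ref{lem:component}.

So some finite sequence of flows brings $x$, and with it a neighborhood of $x$, into $\calE_R$.
By Krener's theorem, an open subset of this neighborhood is reached from $x$ in a time so short
that $\Gamma$ is not met. For almost every point of this subset the subsequent trajectory
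avoids $Z^*$, and then it is proper. Rotations commute with the $X_\kappa$ and can be omitted.
\qed

\section{Shadowing collision chains}
\label{sec:shadow}

In this section $x$ denotes the positions and velocities of the heavy bodies in the inertial
frame. Put
$$
V=|\dot q_0|,\qquad e=\dot q_0/V,\qquad K=\mu V^2/2,\qquad z=(x,\ln V).
$$
Fix a compact set $\calD$ of states without collisions and $K_1>0$. We assume that
$x\in\calD$, $K\le K_1$ and $V$ is large. Then $\mu=O(V^{-2})$, and $x$ differs from its
projection to $\calM$ by $O(1/V)$. All estimates are uniform in $\mu$.

Let $e_{ij}=(q_j-q_i)/r_{ij}$. A pair $\{i,j\}$ is {\it $\sigma$-clear} if all other heavy bodies
are at distance at least $\sigma$ from the segment $[q_i,q_j]$. A step $j\to k$ is
{\it $\sigma$-admissible} after $i\to j$ if $\{j,k\}$ is $\sigma$-clear and
$|e_{jk}-e_{ij}|\ge\sigma$. These are quantitative forms of the no early collisions and
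direction change conditions of \cite{BN}. We allow $k=i$. For this reason we continue solutions
through collisions of the comet by the usual regularization. Such collisions will be removed
afterwards.

Let $\Sigma_{ij}$ be the section $|q_0-q_i|=|q_0-q_j|$, with variables $(z,q_0,e)$.
Fix $\sigma>0$, and then $\rho>0$ sufficiently small compared with $\sigma$. Suppose that at a
state $x^0\in\calD$ the pair $\{i,j\}$ is $\sigma/2$-clear and $j\to k$ is $\sigma$-admissible.
Consider $z$ and unit vectors $e_\pm$ with
$$
|x-x^0|\le\rho,\qquad |e_--e_{ij}(x^0)|\le2\rho,\qquad |e_+-e_{jk}(x^0)|\le2\rho.
$$
Let $\Pi_-^0(z,e_-)\in\Sigma_{ij}$ and $\Pi_+^0(z,e_+)\in\Sigma_{jk}$ be the points with the
given $z$, with $e=e_\pm$, and with $q_0$ on the ray $q_j\pm\R_+e_\pm$. They are the ends of a
broken line with vertex at $q_j$.

\begin{lem}\label{lem:connect}
For any $\eta'>0$ there exists $V_0$ such that for all $(z,e_-,e_+)$ as above with $V\ge V_0$:
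\begin{itemize}
\item There is a regularized solution of (\ref{eq:full}) joining a point
$\Pi_-(z,e_-,e_+)\in\Sigma_{ij}$ with a point $\Pi_+(z,e_-,e_+)\in\Sigma_{jk}$.
\item The maps $\Pi_\pm$ are $\eta'$-close to $\Pi_\pm^0$ in the $C^1$ norm.
\item All mutual distances except $|q_0-q_j|$ stay bounded below, and the curve $q_0-q_j$ has
bounded length. The duration multiplied by $V$ is $\eta'$-close to the length of the broken line.
\item On any graph $e_+\mapsto(z,e_-)$ with sufficiently small derivative only finitely many of
these solutions have a collision. The required bound on the derivative does not depend on $\eta'$.
\end{itemize}
\end{lem}

The proof is in section \ref{sec:reg}. The connection results of \cite{BN,Bolotin} are
similar, but we need uniformity as the ratio of the colliding masses tends to zero.

The itinerary of the comet will be chosen step by step, according to the current state.
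For this we keep track of a family of solutions. The {\it ideal beam} from $i$ to $j$ with
{\it base} $z$ is the map which takes a unit vector $e$, $|e-e_{ij}|\le\rho$, to the point
$(z,q_0,e)\in\Sigma_{ij}$ with $q_0\in q_i+\R_+e$. Here $\{i,j\}$ is assumed $\sigma/2$-clear.
An {\it $\eta$-beam} is a map into $\Sigma_{ij}$ which is $\eta$-close to an ideal beam in $C^1$.

\begin{lem}\label{lem:step}
For any small $\eta>0$ there exists $V_0$ with the following property. Take an $\eta$-beam from
$i$ to $j$ with $V\ge V_0$, and a step $j\to k$ which is $\sigma$-admissible at its base.
Then a part of the beam is carried by the flow onto an $\eta$-beam from $j$ to $k$. On this part
$e=e_{ij}+O(\eta)$, and only finitely many of its solutions have a collision on the way.
\end{lem}

\proof Let $b(e)$ be the given beam. Apply Lemma \ref{lem:connect} with $\eta'\ll\eta$ and solve
$$
\Pi_-(z,e_-,e_+)=b(e)
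$$
for $(z,e_-,e)$. For $\Pi_-^0$ and the ideal beam this equation says that $z$ is the base,
$e_-=e$, and the rays $q_i+\R_+e$, $q_j-\R_+e$ meet the bisector of $q_i,q_j$ at the same point.
The solution $e=e_{ij}$ is nondegenerate and independent of $e_+$. By the implicit function
theorem, the actual equation has a solution $O(\eta)$-close to it, whose derivative with
respect to $e_+$ is $O(\eta')$. Substituting it in $\Pi_+$ we get a map $O(\eta')$-close in $C^1$
to an ideal beam from $j$ to $k$. \qed

\medskip

We call the new beam a {\it continuation}. Different points of it come from different points of
the old beam. So after any finite number of continuations, all but finitely many solutions of
the last beam have had no collisions.

\begin{lem}\label{lem:kick}
For a solution in Lemma \ref{lem:step}, let $x_\pm,V_\pm,e_\pm$ be the values of $x,V,e$ on the
two sections, and $\Delta t$ the time between them. Then, with $V=V_-$,
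\begin{equation}\label{eq:kick}
V_+-V_-=v_j\cdot(e_+-e_-)+O(1/V),\qquad x_+=\phi^{\Delta t}(x_-)+w+O(\mu),
\end{equation}
where $w$ is the vector which adds $\mu V(e_--e_+)/m_j$ to $v_j$.
\end{lem}

\proof For $\xi=q_0-q_j$ we have $\ddot\xi=-(m_j+\mu)\xi/|\xi|^3+O(1)$. The curve $\xi$ has
bounded length, so its Kepler energy changes by $O(1)$. Hence the values of $|\dot q_0-v_j|^2$ on
the two sections differ by $O(1)$. In particular $V_+-V_-=O(1)$.

If $q_j$ is replaced by the center of mass $Q=q_j+\mu\xi/(m_j+\mu)$, the heavy bodies satisfy
(\ref{eq:N}) with error $O(\mu)$. On the sections $\dot Q=v_j+\mu Ve_\pm/m_j+O(\mu)$.
This gives the second formula. So $v_j$ changes by $O(1/V)$, and expanding $|\dot q_0-v_j|^2$ we
get the first one. \qed

\medskip

Write system (\ref{eq:control}) in the variables $z=(x,\ln V)$ as $\dot z=F(z,u)$.
A continuous curve $z(t)$ is a {\it $\delta$-trajectory with control $u$} if
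$$
\Big|z(t)-z(0)-\int_0^tF(z(s),\tilde u(s))\,ds\Big|\le\delta
$$
for all $t$ and some control $\tilde u$ such that $\tilde u(s)=u(s)$ whenever
${\rm dist}(q(s),\Gamma)>\delta$.

\begin{prop}\label{prop:shadow}
Let $T,\delta>0$. Take $\sigma$, then $\eta$, and then $1/V_0$ sufficiently small. For any
control $u$, any $\eta$-beam with $V\ge V_0$ has a finite sequence of continuations such that for
every solution of the last beam:
\begin{itemize}
\item The values of $z$ on the successive sections are the vertices of a polygonal
$\delta$-trajectory with control $u$ on an interval $[0,T']$.
\item $T\le T'\le T+\delta$, unless the base leaves the domain $x\in\calD$, $K\le K_1$ earlier.
\item The duration of the solution is at most $2T'$.
\end{itemize}
\end{prop}

\proof First take any sequence of admissible steps. For a solution of the last beam, at each
encounter except the last we have
$$
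e_-=e_{ij}+O(\eta),\qquad e_+=e_{jk}+O(\eta),\qquad \Delta t=(r_{ij}+r_{jk}+O(\eta))/2V.
$$
The last encounter changes $z$ by $O(1/V)$. We parametrize the polygon by a clock common to all
solutions, which advances by $(r_{ij}+r_{jk})/2V$ computed at the base of the current beam.

Sum the increments (\ref{eq:kick}), and assign to a flight $i\to j$ the time $r_{ij}/V$ and the
terms with $e_{ij}$ from the encounters at its two ends. These terms add $\mu V\nabla r_{ij}$ to
$v$ and $-\dot r_{ij}/V$ to $\ln V$. Since $\mu V=2K/V$, we obtain
\begin{equation}\label{eq:sum}
z(t)-z(0)=\int_0^tF(z(s),\hat u(s))\,ds+O(\eta+1/V_0),
\end{equation}
where $\hat u(s)$ is concentrated on the pair between which the comet is flying. In particular
$\ln V$ changes at a bounded rate, so $V$ remains large.

It remains to choose the steps. There is always an admissible step after $i\to j$: return to the
body nearest to $q_j$ on the segment $(q_j,q_i]$. This step is admissible also at nearby
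configurations, so by compactness one $\sigma$ serves for all of $\calD$.

At a noncollinear configuration $q^*$ more is possible. Call a pair clear if its open segment
contains no body. Then:
\begin{itemize}
\item For any pair $a$, the vector $\nabla\ln r_a$ is a convex combination of such vectors for
clear pairs. Indeed, the segment of $a$ is divided into clear segments $b$, and at $q^*$ we have
$r_a=\sum r_b$, $\nabla r_a=\sum\nabla r_b$.
\item After any step one can reach any clear pair in at most $3N$ admissible steps. Indeed, the
graph of clear pairs is connected. If a path in it goes straight through a body $j$,insert an excursion $j\to l\to j$ along a clear pair, with $q_l$ off this line.
\end{itemize}
Thus on a small ball around $q^*$ these paths are $\sigma$-admissible for some $\sigma>0$, and
any $F(z,u)$ is within $\delta/4T$ of some $F(z,u^*)$ with $u^*$ supported on the pairs clear at
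$q^*$. Cover the configurations of $\calD$ with ${\rm dist}(q,\Gamma)\ge\delta/2$ by finitely
many such balls.

Divide $[0,T]$ into short intervals. If at the start of an interval the base has
${\rm dist}(q,\Gamma)<\delta/2$, make any admissible steps and put $\tilde u=\hat u$.
Otherwise the base stays in one ball during the interval. Take the $u^*$ corresponding to the
mean value of $u$ on the interval, let the comet go back and forth along each clear pair $a$ for
the fraction $u_a^*$ of the interval, and put $\tilde u=u$. Passages between pairs take time
$O(1/V)$. For short enough intervals the integrals of $F(z,\hat u)$ and $F(z,\tilde u)$ differ by
at most $\delta/2$. Now (\ref{eq:sum}) gives the result. \qed

\section{Proof of the main theorems}
\label{sec:proof}

\begin{lem}\label{lem:follow}
Let a proper trajectory of system (\ref{eq:control}) with control $u$ be given on $[0,T]$.
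As $\delta\to0$, the $\delta$-trajectories with control $u$, whose initial values of $(x,K)$ tend
to the given ones, converge to it uniformly.
\end{lem}

\proof We stop the curves when they leave a compact neighborhood of the given trajectory.
By the Arzel\`a--Ascoli theorem, any sequence of them has a convergent subsequence. Since $F$ is
affine in $u$, the limit is a trajectory of (\ref{eq:control}), and its control can be taken
equal to $u$ whenever $q\notin\Gamma$. So it coincides with the given trajectory until the latter
meets $\Gamma$. At this moment $v$ is not tangent to $\Gamma$, so the limit leaves $\Gamma$ at once
and continues to coincide with the given trajectory. There are finitely many such moments. \qed

\medskip

\noindent{\it Proof of Theorem \ref{thm:all}.} Take the trajectory of Theorem \ref{thm:control}
starting at $(x,K_0)$, and choose $\calD,K_1$ to contain a neighborhood of it. Let $\{i,j\}$ be
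the closest pair at $x$; it is clear. Put the comet on the ideal beam from $i$ to $j$ with
$V=\sqrt{2K_0/\mu}$. Translate all positions by $O(\mu)$ and the velocities of the heavy bodies
by $O(\mu V)$, so that the center of mass is at rest at the origin. For small $\mu$ this is an
$\eta$-beam, and all its solutions have $x(0)=x$.

By Proposition \ref{prop:shadow} and Lemma \ref{lem:follow}, this beam can be continued in bounded
time to a beam on which $x$ is close to a given point of $\calE_R$. On it $q_0$ is bounded and
$\mu|\dot q_0|=O(\sqrt\mu)$. Take a solution of the last beam which has had no collisions, and
apply Lemma \ref{lem:escape}. \qed

\medskip

\noindent{\it Proof of Theorem \ref{thm:compact}.} A small compact neighborhood $D'$ of $D$ also
satisfies the assumptions. Put
$$
\lambda(x)=\max_a\Big(-\frac{\dot r_a}{r_a}\Big),\qquad
\omega=\lambda+\frac{\dot r_{12}}{r_{12}}\ge0 .
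$$
The integral of $\omega$ over segments of solutions of (\ref{eq:N}) contained in $D'$ tends to
infinity uniformly with their duration. Otherwise there would be longer and longer segments with
integrals tending to zero, and hence a complete orbit in $D'$ with $\omega\equiv0$. On this orbit
all $r_a/r_{12}$ are nondecreasing and bounded, so its limit set would consist of homographic
orbits.

For large $T_1$ let $D_1$ be the compact set of $y$ with $\phi^t(y)\in D'$ for $0\le t\le T_1$.
There is $\eps_0>0$ such that for $y\in D_1$:
\begin{itemize}
\item $\int_0^{T_1}\lambda(\phi^t(y))\,dt\ge2$, and the solution is not homographic.
\item $H(y)\le-2\eps_0$. This follows from $\dot P=2H+U$, because on $D'$ the function $P$ is
bounded and $U$ is bounded away from zero.
\item The solution meets $\Gamma$ finitely many times on $[0,T_1]$, and at some moment its
distance from $\Gamma$ is at least $2\eps_0$.
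\end{itemize}
For the last property, by analyticity and compactness it is enough to exclude solutions
$q_i=s_i(t)e(t)$, $|e|=1$. For such a solution each $s_i^2\,e\times\dot e$ is constant. Since
$G\ne0$, the solution would be homographic.

For $y\in D'$ let $u_y(t)$ be a control concentrated on a pair which gives the maximum
$\lambda(\phi^t(y))$. Consider a $\delta$-trajectory with control $u_y$ which starts
$\delta$-close to $y$ with $K\le K_0$. Run it until time $T_1$, or until $\phi^t(y)$ leaves $D'$.
On it $K$ changes at most by a factor $L$ depending only on $D'$ and $T_1$. As $K_0,\delta\to0$,
the curve $x(t)$ approaches $\phi^t(y)$ uniformly, by Gronwall's inequality. For $y\in D_1$ the
time spent within distance $\delta$ of $\Gamma$ tends to zero, uniformly by compactness.
So if $K_0$ and $\delta$ are small enough and $y\in D_1$, then $\ln V$ increases by at least 1.
We also require $LK_0<\eps_0/2$.

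Start from a beam with $x(0)=x$ as in the previous proof, but with a large speed $V$ independent
of $\mu$. Apply Proposition \ref{prop:shadow} repeatedly, each time with the control $u_y$, where
$y$ is the state at the base of the current beam. If $y\notin D_1$, the solutions leave $D$
during this stage, or have already left it, and we stop. Otherwise $\ln V$ increases by at least 1.
After $O(|\ln\mu|)$ stages we have either stopped or reached $K_0/L<K\le K_0$.

In the second case run one more stage. If $y\in D_1$, end it at a moment when $\phi^t(y)$ is at
distance at least $2\eps_0$ from $\Gamma$. Then the base lies in a compact set $S$ of pairs
$(x,K)$, independent of $\mu$, on which
$$
{\rm dist}(q,\Gamma)\ge\eps_0,\qquad G\ne0,\qquad H\le-\eps_0,\qquad K_0/L^2\le K\le LK_0.
$$
Take $R>\max_D\|q\|$. By Theorem \ref{thm:control} and Lemma \ref{lem:follow}, $S$ is covered by
finitely many open sets, each with a control whose $\delta$-trajectories, for small $\delta$, end
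near a fixed point of $\calE_R$. One more application of Proposition \ref{prop:shadow} brings the
beam there in bounded time.

The set $S$ and these controls were chosen without reference to beams. So we may choose
$\calD,K_1$ to contain neighborhoods of $D'$ and of all these trajectories, and then choose
$\sigma,\eta,V_0$ common to all stages. Finally, take a solution of the last beam which has had
no collisions. \qed

\medskip

\noindent{\it Proof of Theorem \ref{thm:stable}.} Apply the previous construction to $D=\calT$.
If it does not stop before reaching $S$, the solution breaks up by Lemma \ref{lem:escape}.
The set $D_1$ contains a neighborhood of $\calT$. So it is enough to show that, for small $K_0$,
the solutions stay close to $\phi^t(x)$ while the comet is being accelerated.

Let $t_*$ be the moment when some stage begins, so that $K(t_*)\le K_0$. Since $K$ grows
geometrically from stage to stage, on all earlier sections
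$$
K(t)\le CK_0e^{-2\gamma(t_*-t)},
$$
with $C,\gamma>0$ independent of $K_0$ and $\mu$. By linear stability there is $\tau$ such that
$\|D\phi^t\|\le e^{\gamma t}$ near $\calT$ for $\tau\le t\le\tau+1$. Select section times $t_l$ with
$t_0=0$ and $\tau\le t_{l+1}-t_l\le\tau+1$, and put $d_l=|x(t_l)-\phi^{t_l}(x)|$.
Between $t_l$ and $t_{l+1}$ there are $O(V)$ encounters. By (\ref{eq:kick}), each displaces $x$
from the flow $\phi^t$ by $O(\mu V)$. Hence, as long as $d_l$ is small,
$$
d_{l+1}\le e^{\gamma(t_{l+1}-t_l)}d_l+C'K(t_l),\qquad d_0=0.
$$
Summing a geometric series we get $d_l\le C''K_0$ for $t_l\le t_*$, and a bound of the same form
at $t_*$. \qed

\medskip

\noindent{\it Proof of Proposition \ref{prop:lower}.} Put $\xi_j=q_0-q_j$. Let
$\chi_j=\chi(\xi_j)$, where the smooth function $\chi$ equals 1 near 0. We take its support in a
ball of radius less than $C^{-1}$ and less than a third of the infimum of the mutual distances on
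the orbit of $x$. Define
\begin{gather*}
h_j=\frac{|\dot\xi_j|^2}2-\frac{m_j+\mu}{|\xi_j|},\qquad
Q_j=q_j+\frac{\mu\chi_j\xi_j}{m_j+\mu},\\
h=\sum_j\chi_jh_j+\Big(1-\sum_j\chi_j\Big)\frac{|\dot q_0|^2}2.
\end{gather*}
As long as $|h|\le\mu^{-1/2}$ and $(Q,\dot Q)$ is close to $\phi^t(x)$, we have
$$
\dot h=O(1+|h|),\qquad \ddot Q=\nabla U(Q)+O(\mu(1+|h|)).
$$
Indeed, where $\chi_j\equiv1$, the point $Q_j$ is the center of mass of the comet and the body $j$.
There the perturbation in the Kepler equation for $\xi_j$ is $O(|\xi_j|)$, and
$|\xi_j||\dot\xi_j|=O(1+|h|)$. Elsewhere all accelerations are bounded,
$|\dot q_0|^2=O(1+|h|)$, and $h_j-|\dot q_0|^2/2=O(1+|\dot q_0|)$.

By Gronwall's inequality, $|h|\le C'e^{C't}$ and $|(Q,\dot Q)-\phi^t(x)|\le C'\mu e^{C't}$.
For small $c$ these bounds keep the solution in the above domain for $t\le c|\ln\mu|$.
When the comet is $C$-separated, $(Q,\dot Q)=(q,\dot q)$. \qed

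\section{Regularization of near collisions}
\label{sec:reg}

It remains to prove Lemma \ref{lem:connect}. Put $\eps=1/V$. Derivatives are taken with respect to
$(x,\ln V,e_-,e_+)$ for fixed $\mu=O(\eps^2)$.

The Kepler equation $d^2\zeta/d\theta^2=-m_j\zeta/|\zeta|^3$ has a solution with asymptotic
velocities $e_\pm$. Its eccentricity $b=2/|e_+-e_-|$ is bounded, and with a parameter $\lambda>0$
it is given by
$$
\zeta=\frac{m_jb}2\left(b(e_--e_+)+\lambda e_+-\lambda^{-1}e_-\right),\qquad
\theta=m_j\Big(\frac b2(\lambda-\lambda^{-1})-\ln\lambda\Big).
$$
These formulas are smooth in $e_\pm$, also at $e_+=-e_-$, where they describe a regularized
collision. As $\theta\to\pm\infty$, we have in $C^1$ with respect to $e_\pm$:
\begin{equation}\label{eq:asym}
\zeta=\theta e_\pm+O(\ln|\theta|),\qquad d\zeta/d\theta=e_\pm+O(1/|\theta|).
\end{equation}

In system (\ref{eq:full}) set $\xi=q_0-q_j=\eps^2\zeta$ and $t=\eps^3\theta$. Fix large $\Lambda$.
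We define the required solution by its initial condition at $\theta=-\Lambda$: the heavy bodies
are in the state $x$, and $\zeta$, $d\zeta/d\theta$ are as on the hyperbola above.

First let $|\theta|\le\Lambda$. Replace $q_j$ by the center of mass $Q$ of the comet and the body
$j$. Then $Q,\dot Q$ and the states of the other heavy bodies have $\theta$-derivatives
$O(\eps^3)$, and
$$
d^2\zeta/d\theta^2=-m\zeta/|\zeta|^3+f,\qquad m=m_j+\mu,\qquad f=O(\eps^4).
$$
All these remainders are smooth functions of the variables and of $\eps,\mu$, including at
$\zeta=0$ and $\eps=\mu=0$.

We use the Sperling--Burdet regularization, see \cite{SS}. Take $r=|\zeta|$, the Kepler energy $h$
and the Laplace vector $A$ as additional variables, and let a prime denote $r\,d/d\theta$. Then
\begin{gather*}
\zeta''=2h\zeta-A+r^2f,\qquad r''=2hr+m+r\,\zeta\cdot f,\qquad \theta'=r,\\
h'=\zeta'\cdot f,\qquad A'=2(\zeta'\cdot f)\zeta-(\zeta\cdot f)\zeta'-(\zeta\cdot\zeta')f.
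\end{gather*}
This system is smooth, and we follow it for a bounded interval of the new time. So for fixed
$\Lambda$ and $\eps\to0$, the values of $\zeta$ and $d\zeta/d\theta$ at $\theta=\Lambda$ tend in $C^1$
to those on the hyperbola. Since $\dot Q-v_j=O(\mu V)=O(\eps)$ at $\theta=\pm\Lambda$, the state of
the heavy bodies there tends to $x$ in $C^1$. The length of this part of the curve $\xi$ is
$O(\eps^2)$.

The initial conditions which lead to a collision are obtained by the regularized flow from the set
$\zeta=\zeta'=0$, $r=r'=0$, $|A|=m$. They form a submanifold of codimension $d-1$ which depends
smoothly on $\eps,\mu$. For $\eps=\mu=0$ it consists of the radial orbits. The hyperbola has angular
momentum $m_jb^2\,e_-\times e_+/2$, so as $e_+$ varies it meets this submanifold only at $e_+=-e_-$,
and transversely. This transversality does not involve $\Lambda$. It persists for small $\eps$ and
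on graphs with small derivative, which gives the last item of the lemma.

For $|\theta|\ge\Lambda$ we use the time $s=t/\eps$ and the scaled velocity $w=\eps\dot q_0$. Then
$$
\frac{d\xi}{ds}=w-\eps v_j,\qquad
\frac{dw}{ds}=-\eps^2\frac{m_j\xi}{|\xi|^3}+O(\eps^2),\qquad
\frac{dv_j}{ds}=\eps\mu\frac{\xi}{|\xi|^3}+O(\eps),
$$
and the other components of $x$ have derivatives $O(\eps)$. The remainders are bounded in $C^1$ while
the comet is away from the other bodies. Let $\partial$ be the derivative with respect to one of the
parameters. As long as $s$ is bounded and
\begin{equation}\label{eq:boot}
|\xi|\ge|s|/2,\qquad |\partial\xi|\le2B|s|,\qquad |\partial w|+|\partial x|\le B,
\end{equation}
with $B\ge1$, the $s$-derivatives of $w,x,\partial w,\partial x$ are at most
$CB(\eps+\eps^2s^{-2})$. The integral of this over $|s|\ge\Lambda\eps^2$ is at most
$C'B(\eps+\Lambda^{-1})$. The dependence of the initial moments $s=\pm\Lambda\eps^2$ on $V$ contributes
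$O(\Lambda\eps^2)$ to $\partial\xi$ and $O(\Lambda^{-1})$ to $\partial w,\partial x$.

By (\ref{eq:asym}), inequalities (\ref{eq:boot}) hold strictly at $s=\pm\Lambda\eps^2$ with $B$
independent of $\Lambda$. If $\Lambda$ is large and then $\eps$ is small, the integral bound shows that
they persist. Hence, in $C^1$,
$$
x(s)=x+O(\Lambda^{-1}),\qquad w(s)=e_\pm+O(\Lambda^{-1}),\qquad \xi(s)=se_\pm+O(\Lambda^{-1}).
$$
For small $\rho$ the broken line stays away from the other bodies and crosses the sections transversely.
So the solution does the same, and $\Pi_\pm$ are $O(\Lambda^{-1})$-close to $\Pi_\pm^0$ in $C^1$.
The statements on distances, length and duration follow from the same formulas. Choosing $\Lambda$ in
terms of $\eta'$, and then $V_0$, completes the proof. \qed

\end{document}
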